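\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ep}{\epsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{A universal white noise limit for multidimensional superprocesses in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the multiplicative stochastic heat equation, which governs the density of a population with Mytnik--Sturm branching, in dimension $d\ge3$, as the correlation length of the environment tends to zero. We prove that, when the strength of the environment is tuned in a window just above its critical value, the solutions converge in law to a random flow. This flow depends only on $d$ and on one parameter, and not on the covariance of the environment. It is a counterpart in dimension $d\geq 3$ of the critical two-dimensional stochastic heat flow. The limit has a density, whose moments are finite exactly below the order $1+\frac2d$, and which satisfies no H\"older estimate.
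\end{abstract}

\section{Introduction}
Consider a population of Brownian particles in $\R^d$ whose reproduction is governed by a random environment that is white in time and has correlation length $\ep$ in space. With the branching rule of Mytnik \cite{My} and Sturm \cite{St}, the population density is described by the stochastic partial differential equation (SPDE)
\begin{align}\label{she}
\partial_tu^\ep=\tfrac12\Delta u^\ep+\beta\,\ep^{\frac{d-2}2}\,u^\ep\,(\varphi_\ep*\xi),
\end{align}
where $\xi$ is a space-time white noise, $\varphi_\ep=\ep^{-d}\varphi(\cdot/\ep)$ is a spatial mollifier, and $\beta>0$.

The main result of this paper is that, for $d\ge3$ and suitable $\beta=\beta_\ep$, the solutions of \eqref{she} converge in law as $\ep\to0$. The limit is random, has a density, and does not depend on $\varphi$.

We first recall what is known. In dimension one, superprocesses in random environment have densities that solve SPDEs with space-time white noise (Dawson et al.\ \cite{DVW}). In higher dimensions super-Brownian motion is singular. For this reason Hu, Nualart and Xia \cite{HNX} worked with Mytnik--Sturm branching and a bounded covariance, and they obtained a H\"older continuous density. Their equation also has a transport term, which we omit. It is natural to ask whether spatial correlation is really the price of a density.

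For $d=2$ the white noise limit is the measure-valued critical stochastic heat flow of Caravenna, Sun and Zygouras \cite{CSZ}; see also Tsai \cite{Ts} and Drillick et al.\ \cite{DHP}. For $d\ge3$ and fixed $\beta$, Mukherjee et al.\ \cite{MSZ} found a critical value $\beta_c$. Below it, spatial averages of $u^\ep$ converge to the solution of the heat equation \cite{CNN}. Above it, $u^\ep_t(x)\to0$ in probability. Random continuum models in $d\geq3$ have been built from other noises, with long-range covariance (Mueller and Tribe \cite{MT}) or of L\'evy type (Berger et al.\ \cite{BCL}).

The closest work concerns the lattice version of \eqref{she}, the directed polymer. Junk and Lacoin \cite{JL1,JL2} proved that its partition function is uniformly integrable at $\beta_c$, with tail exponent $1+\frac2d$. Lacoin \cite{La} proved that the transition is of infinite order, and asked for a regime $\beta\downarrow\beta_c$ with a new nontrivial limit. We obtain such a regime for \eqref{she}, and show that its limit is unique and universal.

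Section \ref{s.2} describes the model and Section \ref{s.3} states the results. Sections \ref{s.4} and \ref{s.5} give tail and moment estimates that are uniform near $\beta_c$. They use the stopping argument of Junk \cite{J1} and the localization strategy of \cite{JL1,JL2}, which goes back to Carmona and Hu \cite{CH}. Sections \ref{s.6} and \ref{s.7} study limit points. In Section \ref{s.8} we show that the rate of large bursts of mass changes with the scale according to the equation that Derrida and Retaux \cite{DR} introduced for a toy model of depinning. Section \ref{s.9} shows that every limit point follows the same exponential solution of this equation (for such solutions see \cite{DR,HMP}). The linearization around it has a single unstable mode, which is positive. Limit points are therefore ordered, and this gives uniqueness.

\section{The model}\label{s.2}
Throughout, $d\ge3$, $p_c=1+\frac2d$ and $\bar p=1+\frac1d$. We assume:
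\begin{enumerate}
\item[\textbf{[H]}] $\varphi\ge0$ is smooth, radial, supported in $B(0,\frac12)$, and $\int\varphi=1$.
\end{enumerate}
Put $\kappa=\varphi*\varphi$. We write $P_t$ for the heat kernel of $\frac12\Delta$, and $\W_{s,t}$ for Wiener measure on $C([s,t];\R^d)$ with Lebesgue initial distribution. Define
\[
Z_{s,t}(dB)=\exp\Big(\beta\int_s^t\!\!\int\varphi(y-B_r)\xi(dr,dy)-\tfrac12\beta^2\kappa(0)(t-s)\Big)\W_{s,t}(dB).
\]
The following properties are standard.
\begin{enumerate}
\item[\textbf{[P1]}] $\E Z_{s,t}=\W_{s,t}$. The marginal of $(B_s,B_t)$ has a density $Z_{s,t}(x,y)$, and these kernels satisfy $Z_{r,s}Z_{s,t}=Z_{r,t}$.
\item[\textbf{[P2]}] The measures on non-overlapping time intervals are independent. So are the restrictions of $Z_{s,t}$ to paths staying in open sets at mutual distance at least $1$.
\item[\textbf{[P3]}] The law is invariant under translations, rotations and time reversal. If $v$ is deterministic and $\dot v\in L^2$, the image of $Z_{s,t}$ under $B\mapsto B+v$ has the law of $\exp(\int\dot v\,dB-\frac12\int|\dot v|^2)Z_{s,t}$.
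\end{enumerate}
The fundamental solution of \eqref{she} has the law of
\[
Z^\ep_{s,t}(x,y)=\ep^{-d}Z_{s/\ep^2,t/\ep^2}(x/\ep,y/\ep).
\]
Write $Z_t=Z_{0,t}$ and $\langle F,Z_t\rangle=\iint F(x,y)Z_t(x,y)dxdy$. For a probability measure $\mu$, let $u_t=\mu Z_t$. Its total mass $M^\mu_t$ is a continuous martingale, whose hitting time of $A$ is denoted by $\tau_A$. We write $M_t(x)$ when $\mu=\delta_x$, and put
\[
m_q(t)=\E M_t(x)^q,\qquad \bar m_q(t)=\E\big(Z_t(x,y)/P_t(x,y)\big)^q .
\]
By \textbf{[P3]} these do not depend on $x,y$. Jensen's inequality gives $\E(M_t^\mu)^q\le m_q(t)$, so $m_q$ is submultiplicative. The moment Lyapunov exponent
\[
\gamma_q(\beta)=\lim_{t\to\infty}t^{-1}\log m_q(t)=\inf_{t>0}t^{-1}\log m_q(t)
\]
is convex in $q$, and $\gamma_1=0$. With $v_s=Z_s(0,\cdot)\,Z_{s,t}1$, Gaussian integration by parts gives
\begin{align}\label{ibp}
\frac{\partial m_q(t)}{\partial(\beta^2)}=\frac{q(q-1)}2\int_0^t\E\Big[M_t(0)^{q-2}\iint\kappa(x-y)v_s(x)v_s(y)dxdy\Big]ds .
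\end{align}
Hence $\gamma_q$ is continuous and nondecreasing in $\beta$. By \cite{MSZ}, there is $\beta_c\in(0,\infty)$ such that $M(0)$ is uniformly integrable for $\beta<\beta_c$ and tends to zero for $\beta>\beta_c$.

To \emph{remove} a time interval means to average over the noise in it, that is, to replace its kernel by the heat kernel. We use three elementary inequalities, for $1<q\le2$. First, martingale differences satisfy the von Bahr--Esseen inequality
\begin{align}\label{vbe}
\E\big|\textstyle\sum_iY_i\big|^q\le2\sum_i\E|Y_i|^q .
\end{align}
Second, if $X\ge0$, $\E X=1$ and the $\sigma$-fields $\mathcal G_i$ are independent, then $\mathrm{Ent}\,X=\E(X\log X)$ satisfies
\begin{align}\label{ent}
\mathrm{Ent}\,X\ge\textstyle\sum_i\mathrm{Ent}\,\E(X|\mathcal G_i).
\end{align}
Third, if $\phi'$ is $(q-1)$-H\"older and $\E X=\E X'=m$, then
\begin{align}\label{lip}
|\E\phi(X)-\E\phi(X')|\le C\|X-X'\|_q\big(\|X-m\|_q+\|X'-m\|_q\big)^{q-1}.
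\end{align}

\section{Main results}\label{s.3}
Fix $\vartheta>0$. We tune the environment so that
\begin{align}\label{tune}
\lim_{\ep\to0}\ep^{-2}\gamma_{\bar p}(\beta_\ep)=\vartheta .
\end{align}
By Proposition \ref{crit} below, such $\beta_\ep$ exist and tend to $\beta_c$ from above.

\begin{theorem}\label{main}
For every $d\ge3$ and $\vartheta>0$ there is a family $(\Z^\vartheta_{s,t})_{s<t}$ of random Radon measures on $\R^{2d}$ with the following property. For every $\varphi$ satisfying \textbf{[H]} and every $(\beta_\ep)$ satisfying \eqref{tune}, the family $(Z^\ep_{s,t})_{s<t}$ converges to $\Z^\vartheta$ as $\ep\to0$, in finite-dimensional distributions for the vague topology.
\end{theorem}

Pointwise statements about densities are meant for almost all points.

\begin{theorem}\label{props}
\begin{enumerate}[(i)]
\item $\Z^\vartheta_{s,t}$ has a density with mean $P_{t-s}(x,y)$, and $\Z^\vartheta_{r,s}\Z^\vartheta_{s,t}=\Z^\vartheta_{r,t}$ almost surely for each $r<s<t$.
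\item $\Z^\vartheta$ is the endpoint marginal of random measures on paths that satisfy \textbf{[P1]}--\textbf{[P3]}, where \textbf{[P2]} holds for all disjoint open sets.
\item For $\varrho>0$, the flow $\varrho^{d/2}\Z^\vartheta_{\varrho s,\varrho t}(\sqrt\varrho x,\sqrt\varrho y)$ has the law of $\Z^{\varrho\vartheta}$.
\end{enumerate}
\end{theorem}

The last result shows that the limit is random, and that the H\"older estimates of \cite{HNX} do not survive.

\begin{theorem}\label{reg}
Let $u_t(y)=\int\Z^\vartheta_{0,t}(x,y)dx$ for $t>0$.
\begin{enumerate}[(i)]
\item For $p>1$, $\E u_t(y)^p<\infty$ if and only if $p<p_c$. The growth rates $\Gamma_p=\lim_{t\to\infty}t^{-1}\log\E u_t(y)^p$ satisfy $\Gamma_{\bar p}=\vartheta$ and
\[
\lim_{p\uparrow p_c}(p_c-p)\log\Gamma_p=4/d .
\]
\item $\E u_t(y)^{\bar p}-1\asymp1/\log(1/t)$ as $t\to0$.
\item There are no $t,\delta,C>0$ such that $\|u_t(y+z)-u_t(y)\|_{\bar p}\le C|z|^\delta$ for all $z$.
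\end{enumerate}
\end{theorem}

\section{Tail estimates for the total mass}\label{s.4}
Let $\beta_2$ be the largest $\beta$ for which $\Delta+\beta^2\kappa$ has no positive spectrum. We prove in Appendix A that $\beta_2<\beta_c$. Fix $\beta_-\in(\beta_2,\beta_c)$, and from now on let $\beta\in[\beta_-,\beta_c+1]$. Constants never depend on $\beta$ or $\mu$. Unless stated otherwise, they are uniform for exponents in $[1+\frac1{2d},2]$.

The ground state $\phi_0$ of $\Delta+\beta_-^2\kappa$ is smooth, positive and exponentially decaying, and $\Delta\phi_0+\beta^2\kappa\phi_0\ge2\lambda_0\phi_0$ for some $\lambda_0\in(0,1]$. In this section $M=M^\mu$, and $\zeta$ is an independent exponential time of rate $\theta\in(0,\lambda_0]$.

\begin{lemma}\label{loc}
For $a\ge1$ there is a stopping time $\rho$ such that
\[
\E\Big[1\wedge a^{-2}\sup_{t\le\zeta}(M_t-1)^2\Big]\le C\,\PP(\rho<\zeta),
\]
and such that, on $\{\rho<\infty\}$, $\sup_{t\le\rho}M_t\le Ca$ and $u_\rho$ gives mass at least $ca$ to some unit ball.
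\end{lemma}
\begin{proof}
Let $Q_t=\iint\phi_0(x-y)u_t(dx)u_t(dy)$, and let $\rho_0$ be the first time that $Q_t\ge a^2$. Note that $Q_t\le CM_t\sup_xu_t(B(x,1))$. If $\rho_0=0$, take $\rho=0$. Otherwise, by It\^o's formula, $Q_t-2\lambda_0\int_0^tQ_sds$ is a local submartingale and $d\langle M\rangle_t\le CQ_tdt$. Since $Q$ is bounded up to $\rho_0$, optional stopping of $e^{-\theta t}Q_t$ gives
\[
\E\langle M\rangle_{\rho_0\wedge\zeta}\le C\,\E\int_0^{\rho_0}e^{-\theta t}Q_tdt\le Ca^2\,\PP(\rho_0<\zeta).
\]
By Doob's inequality, the required bound holds with $\rho_0$ in place of $\rho$. Moreover, for a large constant $K$, the event $\sup_{t\le\rho_0}|M_t-1|\le Ka$ has conditional probability at least $\frac12$ given $\rho_0<\zeta$. Set $\rho=\rho_0$ on this event and $\rho=\infty$ elsewhere.
\end{proof}

\begin{lemma}\label{hit}
Let $A\ge2$ and $1<p\le2$. With constants independent of $p$:
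\begin{enumerate}[(i)]
\item if $\theta\ge\gamma_p$, then $\PP(\tau_A<\zeta)\le CA^{-p}$;
\item if $\theta\le\gamma_p$, then $\PP(\tau_A<\zeta)\ge cA^{-p}\,\E[1\wedge\sup_{t\le\zeta}(M_t-1)^2]$;
\item if $1<q<p$ and $\gamma_pT\le1$, then $m_q(T)\le C/(p-q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\nu$ be a probability measure on a unit ball. We claim that
\begin{align}\label{ball}
\E(M_t^\nu)^p\ge c\,m_p(t).
\end{align}
Let $\nu_0$ be uniform on a unit cube. Removing $[0,1]$ gives $\E(M^\nu_{t+1})^p\ge c\E(M^{\nu_0}_t)^p$. The field $Z_1(0,y)/P_1(y)$ is stationary and Lipschitz in every $L^j(\Omega)$. By Kolmogorov's criterion, $\sum_{z\in\mathbb Z^d}\|\sup_{z+[0,1]^d}Z_1(0,\cdot)\|_2<\infty$. Minkowski's inequality then gives $m_p(t+1)\le C\E(M_t^{\nu_0})^p$, and \eqref{ball} follows.

For $\theta'>\gamma_p$ let $\hat m=\int_0^\infty e^{-\theta't}m_p(t)dt<\infty$. Take $\rho$ from Lemma \ref{loc} with $a=A-1$. The Markov property and \eqref{ball} give $\hat m\ge cA^p\,\E(e^{-\theta'\rho})\,\hat m$. Letting $\theta'\downarrow\theta$ proves (i), and (iii) follows by integration.

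Stopping $M^\nu$ at $\tau_A$ gives $c\hat m\le A^p/\theta'+A^p\,\E(e^{-\theta'\tau_A})\hat m$. If $\gamma_p>0$, let $\theta'\downarrow\gamma_p$. Then $\hat m\to\infty$, so that, starting from $\nu$,
\begin{align}\label{low}
\E e^{-\gamma_p\tau_A}\ge cA^{-p}.
\end{align}
We get (ii) by applying \eqref{low} at the time $\rho$ of Lemma \ref{loc} with $a=1$.
\end{proof}

\begin{proposition}\label{tail}
Let $\theta=\gamma_p$ with $p\in[1+\frac1{2d},2]$, and put $\pi_A(\mu)=A^{p-1}\E(M_\zeta-A)_+$. Then $\pi_A(\mu)\asymp\E[1\wedge(M_\zeta-1)^2]$ for $A\ge2$. Moreover, $\pi_{sA}(\mu)/\pi_A(\mu)\to1$ as $A\to\infty$, uniformly in $s\ge1$, $\mu$, $\beta$ and $p$.
\end{proposition}
\begin{proof}
The lower bound follows from $\E(M_\zeta-A)_+\ge A\PP(\tau_{2A}<\zeta)$ and Lemma \ref{hit} (ii). By Lemma \ref{hit} (i), $\pi_A\le C\PP(\tau_{3/2}<\zeta)$, and $\PP(M_\zeta\ge\frac54\,|\,\tau_{3/2}<\zeta)\ge c$ by uniform integrability. This gives the upper bound.

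Let $\mathcal U_\eta$ be the set of probability measures with mass at least $1-\eta$ in some ball of radius $\eta$. We need two facts.

(a) \emph{On $\mathcal U_\eta$ we have $|\pi_A(\mu)-\pi_A(\delta_0)|\le\omega(\eta)$ for all $A\geq2$, where $\omega(0+)=0$.} Indeed, after a translation, $\mu Z_1-\delta_0Z_1$ is small in $L^2(\Omega;L^1)$. By Lemma \ref{hit} (i), $D=|M^\mu_\zeta-M_\zeta(0)|$ is small in weak $L^p$. The event $M^\mu_\zeta\vee M_\zeta(0)>A$ has probability at most $CA^{-p}$, so the integral of $D$ over it is $o(1)A^{1-p}$.

(b) \emph{There are $K(\eta)$ and $\delta(\eta)>0$ with $\PP(\tau_K<\zeta,\ u_{\tau_K}/K\in\mathcal U_\eta)\ge\delta\pi_2(\mu)$.} To see this, use Lemma \ref{loc} with $a=1$. Choose $\eta'$ with $\inf_{|x|\le\eta'}\kappa>\sup_{|x|\ge\eta/2}\kappa$, and $x_0$ with $u_\rho(B(x_0,\eta'))\ge c\eta'^d$. For large $K$, the measure $e^{s\kappa(\cdot-x_0)}u_\rho$ has a fraction $1-\eta/2$ of its mass in $B(x_0,\eta/2)$ whenever its mass exceeds $K/2$. Its mass exceeds $2K$ at some deterministic $s=s_0$. Add the drift $s_0(\beta t_1)^{-1}\varphi(\cdot-x_0)$ to $\xi$ on $[\rho,\rho+t_1]$. For small $t_1$, with probability at least $\frac12$, the solution follows this curve of measures as closely as we wish in the bounded Lipschitz distance. Girsanov's theorem gives (b).

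Now let $r_A=\pi_{sA}/\pi_A$, and let $I_A$ be the smallest closed interval containing its range. The Markov property gives $\pi_{KA}(\mu)=K^p\E[\pi_A(u_{\tau_K}/K);\tau_K<\zeta]$ for all $K>1$. Hence $r_{KA}(\mu)$ is an average of values of $r_A$, and the $I_A$ decrease. By (b), for $K=K(\eta)$ this average puts weight at least some $\delta'(\eta)>0$ on $\mathcal U_\eta$. By (a) and $\pi_A(\delta_0)\geq c$,
\[
|I_{KA}|\le(1-\delta')|I_A|+C\delta'\omega(\eta).
\]
Thus $|I_A|\to0$ uniformly. Finally $1\in I_A$, because the products $\prod_{i<j}r_{s^iA}=\pi_{s^jA}/\pi_A$ stay between two positive constants.
\end{proof}

\section{Moment estimates for the transition density}\label{s.5}
Let $1<q\le2$. For a signed measure $f$, put $N_r(f)=\sum_z|f|(\square_z)^q$, where the $\square_z$ are the cubes of the grid $r\mathbb Z^d$. Thus $N_r(f)\le r^{d(q-1)}\|f\|_{L^q}^q$. Let $B^*=\sup_{s\le r^2}|B_s-B_0|$.

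\begin{lemma}\label{strip}
Let $1\le r^2\le t$ and $D=Z_t-P_{r^2}Z_{r^2,t}$. Then
\begin{align}
\E|fDg|^q&\le Cm_q(t)\|g\|_\infty^qN_r(f),\label{sa}\\
\E\|fD\|_{L^q}^q&\le C\bar m_q(t)\,t^{-d(q-1)/2}N_r(f).\label{sb}
\end{align}
If $t=r^2$ and the path functional $\Phi$ satisfies $|\Phi|\le F(B_0,B_t)$, then
\begin{align}\label{sc}
\E\Big|\int\Phi\,d(Z_t-\W_{0,t})\Big|^q\le C\bar m_q(t)\,t^{d(q-1)/2}\langle F^q,P_t\rangle .
\end{align}
If $\Phi$ vanishes on $\{B^*\le\ell r\}$, the last constant may be replaced by $C_j\ell^{-j}$, for any $j$.
\end{lemma}
\begin{proof}
By \textbf{[P3]}, a Cameron--Martin weight changes neither the $L^q(\Omega)$-norm of the mass of $Z_t(x,\cdot)$ nor the $L^q(\Omega\times\R^d)$-norm of its density. Since $|z|^j\le C_j\cosh z$, the weight $|B_{s'}-B_s|^j$ multiplies these norms by at most $C_j|s'-s|^{j/2}$. We have $(B^*)^j\le C_j\sum_i2^{ij/4}\sum_I|B(I)|^j$, where $B(I)$ runs over the increments on the dyadic intervals of length $2^{-i}r^2$. So, for $j\ge5$, restriction to $\{B^*\ge\ell r\}$ multiplies the norms by at most $C_j\ell^{-j}$. For $t=r^2$, shifts with $v_0=v_t=0$ give the same bound for $\|Z_t(x,y)\|_q$, with an extra factor $(1+|x-y|/r)^j$.

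Split the paths according to the cube of $B_0$ and to $\ell=\lfloor B^*/r\rfloor$. For fixed $\ell$, the cubes fall into $C(1+\ell)^d$ classes. Within a class, the contributions are independent given the noise after time $r^2$. Apply \eqref{vbe} in each class, and then Minkowski's inequality. In the case of \eqref{sc}, the extra factor is absorbed by H\"older's inequality in $y$.
\end{proof}

\begin{lemma}\label{spread}
For all $\mu$, $r$ and $T$,
$\ \frac1T\int_0^T\E N_r(u_s)ds\le C\,\E(M_T^\mu)^q\,(r^2/T)^{q-1}$.
\end{lemma}
\begin{proof}
The function $g(x)=(1+|x|^2/r^2)^{1-d/2}$ satisfies $\Delta g\le-cr^{-2}\1_{\{|x|\le dr\}}$. By It\^o's formula, the drift of the nonnegative process $M_t^{q-2}\iint g(x-y)u_t(dx)u_t(dy)$ is at most
\[
-cr^{-2}M_t^{q-2}\textstyle\sum_zu_t(\square_z)^2\,dt+CM_t^{q-2}d\langle M\rangle_t .
\]
Hence $\E\int_0^TM_s^{q-2}\sum_zu_s(\square_z)^2ds\le Cr^2\E M_T^q$. Conclude by H\"older's inequality, using $N_r(u)\le(M^{q-2}\sum_zu(\square_z)^2)^{q-1}(M^q)^{2-q}$.
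\end{proof}

By \eqref{sa} and Lemma \ref{spread}, if $1\le r^2\le T\le t/2$, there is $s\le T$ with
\begin{align}\label{forget}
\E\big|M_t-u_sP_{r^2}Z_{s+r^2,t}1\big|^q\le Cm_q(t)^2(r^2/T)^{q-1}.
\end{align}
A lattice estimate related to the next one is due to Junk \cite{J2}.

\begin{proposition}\label{llt}
$\bar m_q(T)\le Cm_q(T)^{1+d/2}$.
\end{proposition}
\begin{proof}
Let $m=m_q(T)$ and $X=\sup_{t\le T}\bar m_q(t)<\infty$. Jensen's inequality and stationarity give $\E\|fZ_t\|^q_{L^q}\le m\|f\|^q_{L^q}$ for $t\le T$. Also $\|fP_{r^2}\|_{L^q}^q\le Cr^{-d(q-1)}N_r(f)$. Take $\mu=\delta_0$, $r^2=\eta t$ with $\eta\le\frac12$, and $s\le t/2$ with $\E N_r(u_s)\le Cm\eta^{q-1}$. Removing $[s,s+r^2]$ and using \eqref{sb}, we get
\[
\bar m_q(t)\le Cm\eta^{q-1}\big(X+m\eta^{-d(q-1)/2}\big).
\]
With $\eta^{q-1}=1/(2Cm)$ this is at most $X/2+Cm^{1+d/2}$. This step required $t\ge1/\eta$. For smaller $t$, use $\bar m_q(t)\le Cm(1+t)^{d(q-1)/2}\le Cm^{1+d/2}$.
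\end{proof}

\begin{proposition}\label{crit}
\begin{enumerate}[(i)]
\item For $1<p_0<p_1<p_c$ we have $\gamma_{p_1}\le C(p_0,p_1)\gamma_{p_0}$.
\item For $1<p<p_c$, $\gamma_p(\beta)=0$ if and only if $\beta\le\beta_c$.
\item At $\beta=\beta_c$ we have $\gamma_p>0$ for $p>p_c$, and $\sup_tm_q(t)\ge c/(p_c-q)$ for $q<p_c$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textbf{(i)} Fix $p_2\in(p_1,p_c)$; constants may now depend on the $p_i$. We may assume $\gamma_{p_1}>0$. Let $T_2=1/(\gamma_{p_2}\wedge\lambda_0)$, and let $S<\infty$ satisfy $\gamma_{p_0}S\le1$. Then $m_q(2S)\le C$ for $q=(1+p_0)/2$. With $M=M(0)$, we claim that
\begin{align}\label{incr}
\E|M_{2T}-M_T|\le C(T/S)^c\qquad(T_2\le T\le S).
\end{align}
Let $N=S/T$ be large, $K=N^\delta$ with $\delta$ small, $r^2=1\vee(T/K)$, $\mu=P_{r^2}$, and $D=\E|M^\mu_{2T}-1|$. By \eqref{forget} and convexity, the left side of \eqref{incr} is at most $2D+C(r^2/T)^c$.

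Let $\widetilde M$ be the part of $M^\mu_{KT}$ carried by paths staying in $B(0,K\sqrt T)$. Lemma \ref{hit} (ii) with $\theta=1/T$ gives
\[
\E(\widetilde M-A)_+\ge A\big(cD^2A^{-p_2}-Ce^{-cK}\big).
\]
The set $[S/2,S]\times B(0,\sqrt S)$ contains $cN^{1+d/2}K^{-d-1}$ disjoint translates of the cylinder $[0,KT]\times B(0,2K\sqrt T)$. The conditional expectation of $M_S$ given the noise in one of them dominates a copy of $c_0(NK)^{-d/2}\widetilde M$. With $A=2(NK)^{d/2}/c_0$, inequality \eqref{ent} yields
\[
C\ge\mathrm{Ent}\,M_S\ge N^{1+d/2}K^{-d-1}\big(cD^2(NK)^{-dp_2/2}-Ce^{-cK}\big).
\]
Since $dp_2/2<1+d/2$, we get $D\le CN^{-c}$ for small $\delta$. If $r=1$, then $D\ge c$, so $N$ is bounded. This proves \eqref{incr}.

We have $\PP(\tau_{A/2}\le T_2)\le CA^{-p_2}$. By \eqref{low}, $\PP(\tau_A\le T_1)\ge cA^{-p_1}-e^{-K'}$ for $T_1=K'/\gamma_{p_1}$. Fix $A$ large and then $K'$ large. Doob's inequality gives $\E|M_{T_1}-M_{T_2}|\ge c$. Summing \eqref{incr} over dyadic times shows that $S\le CT_1$, which is (i).

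\textbf{(ii)} If $\beta<\beta_c$, then $A\PP(\tau_A<\infty)\to0$. By \eqref{low}, $\gamma_{p_0}=0$ for $p_0$ near $1$. Now use (i), and continuity at $\beta_c$. Conversely, $\gamma_p=0$ implies uniform integrability by Lemma \ref{hit} (iii).

\textbf{(iii)} The expectation in \eqref{ibp} is at most $C\E N_1(v_s)$. For $q>p_c$, Proposition \ref{llt} then gives $\partial_\beta m_q(t)\le C_qm_q(t)^{2+d/2}$, because $s^{-d(q-1)/2}$ is integrable at infinity. If $\gamma_p(\beta_c)=0$ for some $p>q$, then $m_q$ is bounded at $\beta_c$, hence also slightly above $\beta_c$, which is impossible. Letting $p\downarrow p_c$ in \eqref{low} gives $\PP(\tau_A<\infty)\ge cA^{-p_c}$, and Doob's inequality gives the last claim.
\end{proof}

\section{Limit points}\label{s.6}
Assume \eqref{tune}, and regard $Z^\ep_{s,t}$ as a measure on rescaled paths. By Lemma \ref{hit} (iii) and Propositions \ref{llt} and \ref{crit}, its moments $m^\ep_q(t)$ and $\bar m_q^\ep(t)$ are bounded for $q<p_c$, uniformly in $\ep$ and locally uniformly in $t$.

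\begin{lemma}\label{limit}
Every sequence $\ep\to0$ has a subsequence along which $Z^\ep$ converges in finite-dimensional distributions to some $\Z$, and $\ep^{-2}\gamma_p(\beta_\ep)\to\Gamma_p\in(0,\infty)$ for $1<p<p_c$. The limit satisfies \textbf{[P1]}--\textbf{[P3]}, with \textbf{[P2]} for disjoint open sets. For $q<p_c$ it satisfies Lemmas \ref{strip} and \ref{spread} for all $r>0$, and Proposition \ref{llt}.
\end{lemma}
\begin{proof}
The measures are tight because their mean is fixed. By \eqref{sa} and time reversal, integrals of bounded continuous functionals with bounded support in the initial point are asymptotically equicontinuous in $(s,t)$, in $L^1$. So a diagonal argument applies, and the limit is $L^1$-continuous in $(s,t)$. For $\Gamma_p$, use convexity and Proposition \ref{crit} (i).

Uniform integrability preserves the mean. Independence and the symmetries pass to the limit, as do \eqref{sa} and Lemma \ref{spread} for absolutely continuous data. By lower semicontinuity of $L^q$-norms, the endpoint marginal has a density and $\bar m_q$ is locally bounded.

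Let $f,g\in C_c$. By \eqref{sa}, $f\Z_{r,t}g$ is the $L^q$-limit of $f\Z_{r,s}P_h\Z_{s+h,t}g$ as $h\to0$. By \eqref{sa} for the limit, applied conditionally on $\Z_{r,s}$, so is $f\Z_{r,s}\Z_{s,t}g$. This proves \textbf{[P1]}. Lemma \ref{spread} extends to almost every point mass by Fatou's lemma. The proofs of Lemma \ref{strip} and Proposition \ref{llt} now apply to $\Z$.
\end{proof}

We call $\Z$ a \emph{limit point}. From now on $M$, $m_q$ and $\bar m_q$ refer to $\Z$. Scales are indexed by a large real number $n$. We set
\[
h_n=e^{-2n/d},\qquad p_n=\sup\{p<p_c:\Gamma_p\le1/h_n\},\qquad b(n)=p_c-p_n .
\]
The function $b$ is continuous and decreases to $0$. Let $\zeta_n$ be an independent exponential time of mean $h_n$. We always write $q=p_c-\sigma$.

By Proposition \ref{crit} (iii), the solution $p$ of $\gamma_p(\beta_\ep)=\ep^2/h_n$ tends to $p_n$. Hence Proposition \ref{tail} holds for $\Z$, $\zeta_n$ and $p_n$. For integrable $f\ge0$ we can thus define
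\[
\fa_n(f)=\lim_{A\to\infty}A^{p_n-1}\E(f\Z_{\zeta_n}1-A)_+ .
\]
This functional is monotone, superadditive, translation invariant and homogeneous of degree $p_n$. For a probability density $\mu$ and $q<p_n$,
\begin{align}\label{equiv}
\fa_n(\mu)\asymp\E[1\wedge(M^\mu_{\zeta_n}-1)^2]\asymp\mathrm{Ent}\,M_{\zeta_n}^\mu\asymp(p_n-q)\big(\E(M^\mu_{\zeta_n})^q-1\big).
\end{align}

\begin{lemma}\label{amp}
We have $b(n)>0$ and $\sup_\mu\fa_n(\mu)\asymp b(n)$. For $2b(n)\le\sigma\le1/d$,
\begin{align}\label{mom}
m_q(h_n)-1\asymp b(n)/\sigma,\qquad\sup_{t\le h_n}\bar m_q(t)\le C .
\end{align}
\end{lemma}
\begin{proof}
We claim that, for $t'>t$,
\begin{align}\label{fact}
\limsup_\ep m_q^\ep(t)\le\frac C\sigma m_q(t),\qquad\liminf_\ep m^\ep_q(t')\ge\frac c\sigma m_q(t).
\end{align}
By Lemma \ref{hit} (iii), $m_q^\ep(\delta)\le C/\sigma$ for small fixed $\delta$. Apply \eqref{forget} with $T=\delta/\ep^2$, and let $\ep\to0$ and then $r^2/T\to0$. This gives the first bound. For the second, remove $[\ep^2t_0,\ep^2t_0+2\delta]$, and use $P_{2\delta}(\cdot-x)\ge cP_\delta$ for $|x|\le\sqrt\delta$. The lower limit is then at least $c\,\E(M_t^{P_\delta})^q$ times the $q$-th moment of the unscaled model at $\beta_c$ and time $t_0$. Let $\delta\to0$ and $t_0\to\infty$, and use Proposition \ref{crit} (iii).

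By \eqref{fact} and Proposition \ref{tail}, $\E m_q(\zeta_n)\asymp\sigma/(\sigma-b(n))$. Let $\sigma\downarrow b(n)$ and compare with \eqref{equiv} to get $\sup_\mu\fa_n(\mu)\asymp b(n)$. If $b(n)=0$, then $M\equiv1$. This contradicts \eqref{fact}, since $\liminf m_q^\ep(t)\ge e^{\Gamma_qt}$. Finally, $\E m_q(\zeta_n)-1\asymp b(n)/\sigma$ in the stated range. Monotonicity, submultiplicativity and Proposition \ref{llt} give \eqref{mom}.
\end{proof}

By Lemma \ref{hit} (iii), $e^{\Gamma_qt}\le\liminf m_q^\ep(t)$, and by Lemma \ref{hit} (i), $\limsup m_q^\ep(t)\le C_{p,q}e^{\Gamma_pt}$ for $q<p<p_c$. So \eqref{fact} also shows that $\Gamma_q$ is the exponential growth rate of $m_q$.

\section{Estimates at small scales}\label{s.7}
Fix a limit point. An \emph{$n$-block} is a cube of side $\sqrt{h_n}$, that is, of volume $e^{-n}$. For a cube $\square$ of at least this volume, put
\[
a(n,\square)=\fa_n(\1_\square)\big/\big(|\square|\,h_n\,e^{nb(n)}\big).
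\]
Let $a(n)$ be the value for an $n$-block. It equals $\fa_n$ of the uniform law on the block. Superadditivity gives $a(n,\square)\ge ca(n)$. We write $n^{-\infty}$ for a quantity that is $O(n^{-j})$ for every $j$.

\begin{lemma}\label{lower}
Let $n'\ge n+1$ and $e^{-n'}\le|\square|\le e^{-n}$. Then
\[
a(n)\ge c\,e^{b(n')(n'-n)}a(n',\square),\qquad b(n)\ge c(n'-n)a(n').
\]
\end{lemma}
\begin{proof}
Write $\zeta_n$ as a geometric sum of copies of $\zeta_{n'}$. Condition on these times and apply \eqref{ent} to the resulting intervals. With \eqref{equiv}, this gives
\[
\fa_n(\mu)\ge\frac c{h_{n'}}\int_0^{h_n}\fa_{n'}(\mu P_s)ds .
\]
Take $\mu$ uniform on an $n$-block for the first bound, and on an $n'$-block for the second. In each case bound $\mu P_s$ below by a multiple of the indicator of a cube, and use superadditivity. In the second case this gives $\fa_{n'}(\mu P_s)\ge ca(n')h_{n'}/s$ for $s\ge h_{n'}$.
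\end{proof}

\begin{lemma}\label{upper}
Let $\delta>0$, $2b(n)\le\sigma\le\sigma_0(\delta)$ and $t\le h_n$. Then for $f\geq0$,
\[
\E\Big|\int f(M_t-1)\Big|^q\le\omega_n\,e^{-n(q-1)}\|f\|_{L^q}^q,\qquad\omega_n=C_\delta n^\delta\Big(\frac{a(n)}\sigma+a(n)^{q/2}+n^{-10}\Big).
\]
\end{lemma}
\begin{proof}
By \eqref{sc}, paths that move further than $n^{\delta'}\sqrt{h_n}$ contribute $n^{-\infty}$ to $\omega_n$. So \textbf{[P2]} and \eqref{vbe} reduce the claim, at the cost of a factor $n^{C\delta'}$, to $f$ supported in one $n$-block $\square$, centered at $0$. For $p<p_n$, H\"older's inequality and stationarity give, at time $\zeta_n$,
\[
\E\Big(\int fM\Big)^p\le\int f(x)^p\,\E\Big[M(x)\Big(\int_{x+2\square}M\Big)^{p-1}\Big]dx\le\frac{\|f\|_{L^p}^p}{|\square|}\E\Big(\int_{3\square}M\Big)^p .
\]
Multiply by $p_n-p$ and let $p\uparrow p_n$. This yields $\fa_n(f)\le Ca(n)|\square|^{p_n-1}\int f^{p_n}$.

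Normalize $f$ so that $f^q$ has average $1$ on $\square$, and let $v\le1$ be the average of $f$. By \eqref{mom}, a part of $f$ with average at most $n^{-10}$ can be discarded. So we may assume $f\le n^C$ and $v\ge n^{-10}$. Then $\mu=f/\int f$ satisfies $\fa_n(\mu)\le Cn^{C\sigma}v^{-q}a(n)$. By \eqref{equiv}, $\E|M^\mu_t-1|^q\le C(\fa_n(\mu)/\sigma+\fa_n(\mu)^{q/2})$. Multiplying by $(v|\square|)^q$ finishes the proof.
\end{proof}

\begin{proposition}\label{apriori}
$b(n)=n^{-1+o(1)}$, $a(n)=n^{-2+o(1)}$, and $b(n-\sqrt n)\le Cb(n)$.
\end{proposition}
\begin{proof}
By \eqref{mom} there is $K$ such that $\sigma=2b(n_1)\ge2Kb(n_2)$ implies $\E|M_{h_{n_1}}(x)-M_{h_{n_2}}(x)|^q\ge c$. Cut each interval $[h_{j+1},h_j]$ into pieces of length at most $h_{n(j)}$, where $n(j)\ge j$ is ours to choose. By \eqref{vbe}, \eqref{mom} and Lemma \ref{upper},
\begin{align}\label{sum}
c\le\sum_{j\in n_1+\mathbb N,\ j\le n_2}\omega_{n(j)}\,e^{\sigma(n(j)-j)} .
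\end{align}
Put $\mathsf k(n)=nb(n)$, and first take $n(j)=j$. If $b(n_2)=b(n_1)/K$, Lemma \ref{lower} gives $a(j)\le C\mathsf k(n_1/4)n_1^{-2}e^{-c\sigma j}$ in the sum. So, whenever $\mathsf k(n_1)\ge1$,
\[
e^{c\mathsf k(n_1)}\le C_\delta n_1^\delta\big(1+\mathsf k(n_1/4)\big).
\]
Used twice, this gives first $\mathsf k(n)=O(\log n)$ and then $\mathsf k(n)=o(\log n)$. By Lemma \ref{lower}, $a(n)\le n^{-2+o(1)}$.

Next take $n(j)=n_2=n$ and $\sigma=2K(b(n)+1/n)$. Then \eqref{sum} gives $\omega_n\ge n^{-1-o(1)}$. Since $q$ is near $p_c>1$, this forces $a(n)\ge n^{-2-o(1)}$. Lemma \ref{lower} now gives $b(n)\ge n^{-1-o(1)}$. Finally, with $n(j)=j$, these bounds show that \eqref{sum} cannot hold with $n_2-n_1\le\sqrt{n_2}$.
\end{proof}

From now on $w=\lfloor\log_2n\rfloor^2$, so that $e^{-cw}=n^{-\infty}$.

\begin{lemma}\label{window}
Let $w\le k\le n/2$, $2b(n-k)\le\sigma\le C/k$, $t\le h_{n-k}$ and $h'\ge h_{n+w}$. Then
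\[
\E\Big|\frac{P_{h'}\Z_tP_{h'}(x,y)}{P_{t+2h'}(x,y)}-1\Big|^q\le n^{o(1)}\,k\,\Big(\frac1{\sigma n^2}+n^{-p_c}\Big).
\]
\end{lemma}
\begin{proof}
By \textbf{[P3]} we may take $x=y=0$. Cut $[0,t]$ into intervals of length at most $h=h_{n+2w}$ and use \eqref{vbe}. The martingale increment at time $s$ is $\langle u_s\otimes g_s,\Z_{s,s+h}-P_h\rangle$, where $g_s$ is a Gaussian of variance at least $h'$ and $\|u_s(z)\|_q\le CP_{s+h'}(z)$. By \eqref{sc}, evaluating $g_s$ at the initial instead of the final point costs $n^{-\infty}$ in total. Lemma \ref{upper} bounds what remains by $C\omega_{n+2w}\sum_{j\le1+t/h}j^{-1+d\sigma/2}\le Ck\,\omega_{n+2w}$.
\end{proof}

\section{Comparison of two flows across scales}\label{s.8}
Let $\Z$ be a limit point. Let $\Z'$ be an independent limit point, possibly for another $\varphi$ and $\vartheta$, or else the deterministic flow $\W$. Primes refer to $\Z'$. For $F\ge0$ put
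\[
\Delta_t(F)=\E e^{-\langle F,\Z_t\rangle}-\E e^{-\langle F,\Z'_t\rangle}=\E\Psi(\langle F,\Z_t\rangle)-\E\Psi(\langle F,\Z_t'\rangle),
\]
where $\Psi(z)=e^{-z}-1+z$. Let $\square_n$ be a cube of side $R=e^w\sqrt{h_n}$, and let $X_n=\langle\1_{\square_n\times\square_n},\Z_{h_n}\rangle$. Define $\psi_n$ and $G$ by
\[
\psi_n(\lambda)=\frac{\E\Psi(\lambda X_n)}{h_nR^d}=\lambda^{p_c}G(n,x),\qquad x=n-\log\lambda .
\]
Thus $G(n,x)$ measures the rate of bursts whose mass is $e^x$ times that of an $n$-block. Write $\delta\psi=\psi-\psi'$ and $\delta G=G-G'$.

Put $\alpha(n)=a(n,\square_n)\int_0^\infty e^{-z}z^{1-p_n}dz$. Since $\Psi(\lambda X)=\int_0^\infty\lambda^2e^{-\lambda A}(X-A)_+dA$, Proposition \ref{tail} gives, uniformly in $x\ge w^2$,
\begin{align}\label{expo}
\E\Psi\big(\lambda\1_{\square_n}\Z_{\zeta_n}1\big)=(1+o(1))\,h_nR^d\lambda^{p_c}\,\alpha(n)e^{b(n)x}.
\end{align}
With Lemma \ref{lower} and Proposition \ref{apriori} we obtain, for $x\ge w^2$ and $n'\ge n+w^2$,
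\begin{align}\label{Gup}
G(n,x)\le C\alpha(n)e^{b(n)x},\qquad\alpha(n)=n^{-2+o(1)},\qquad\alpha(n')\le C\alpha(n).
\end{align}

\subsection{General test functions}
We pass from scale $n$ to scale $l=n-k$, where $n^{1-1/d}\le k\le3n^{1-1/d}$. Let $\sigma=n^{-1+o(1)}$ be at least $2b(l)$ and $2b'(l)$. Put $h=h_n$, $H=h_l$ and
\[
\|F\|_n^q=e^{-n(q-1)}\langle F^q,P_{h_n}\rangle=h_ne^{\sigma n}\langle F^q,P_{h_n}\rangle .
\]
By \eqref{lip}, \eqref{sc} and \eqref{mom},
\begin{align}\label{crude}
|\Delta_h(F)|\le C\|F\|_n^q .
\end{align}
We call an error \emph{negligible} if it is at most $n^{-\infty}\|F\|_l^q$ in total. The symbol $\varepsilon_n$ stands for $n^{-2-p_c+o(1)}$.

Divide $[0,H]$ into $J$ \emph{slices} of length $h$, separated and flanked by $J+1$ \emph{strips} of equal length $h_-\in[h_{n+w},2h_{n+w}]$. Remove the strips. Let $U_i$ be the resulting kernel of $\Z$ before slice $i$, and $V_i$ that of $\Z'$ after it. Set
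\[
F_i(x,y)=\iint U_i(x_0,x)F(x_0,y_0)V_i(y,y_0)\,dx_0dy_0 .
\]
By Minkowski's and Jensen's inequalities and \eqref{mom}, $\E\|F_i\|_n^q\le C\|F\|_l^q/J$. The same bound and \eqref{sc} show that removing the strips, one at a time, has a negligible effect. Exchanging the slices one at a time, we get
\begin{align}\label{tele}
\Delta_H(F)=\textstyle\sum_i\E\Delta_h(F_i)+\text{negligible}.
\end{align}
By \eqref{crude} we may, and do, omit the slices within $He^{-w}$ of $0$ or $H$.

Let $h_+\asymp h_{n-w^2}$ be the length of a run of consecutive slices together with their flanking strips. Let $\mathcal G_i$ be generated by the slices at distance at least $h_+$ from slice $i$. Then $\bar F_i=\E(F_i|\mathcal G_i)$ has the form $P_{h_+}\widetilde F_iP_{h_+}$. Put
\[
F_i^*=(P_{h_+}\widetilde F_i^qP_{h_+})^{1/q}\ge\bar F_i,\quad \mathsf m_i=\langle\bar F_i,P_h\rangle,\quad\lambda_i(z)=\bar F_i(z,z),\quad\mathcal S_i=\{\|F_i^*\|_n\le e^{-w^3}\}.
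\]
On $\mathcal S_i$ we have $\lambda_i\le Ce^{n-w^3}$. As above, $\E\|F_i^*\|_n^q\le C\|F\|_l^q/J$, and
\begin{align}\label{weights}
\sum_ihe^{\sigma n}\E\int\lambda_i^q\le C\|F\|_l^q,\qquad\sum_ih\,\E\int\lambda_i\le CH\langle F,P_H\rangle .
\end{align}

\begin{proposition}\label{step}
There is a positive measure $\mathfrak n$ on nonnegative test functions, with $\int\|\cdot\|_n^q\,d\mathfrak n\le n^{-1+o(1)}\|F\|_l^q$, such that up to a negligible error
\begin{align}\label{stepf}
\Delta_H(F)={}&\sum_ih\,\E\Big[\1_{\mathcal S_i}e^{-\mathsf m_i}\int\Big(\delta\psi_n(\lambda_i(z))+O(\varepsilon_n)e^{\sigma n}\lambda_i(z)^q\Big)dz\Big]\nonumber\\
&+\sum_i\E\big[\1_{\mathcal S_i^c}\Delta_h(F_i)\big]+\int\Delta_h\,d\mathfrak n .
\end{align}
If $\|F\|_l\le e^w$, then $\sum_i\E[\1_{\mathcal S_i^c}\|F_i\|_n^q]\le kn^{-1+o(1)}\|F\|_l^q$.
\end{proposition}
\begin{proof}
For the last claim, note that $\PP(\mathcal S_i^c)\le Ce^{qw^3}\|F\|_l^q/J=n^{-\infty}$. Also $\E\|F_i-\E F_i\|_n^q\le kn^{-1+o(1)}\|F\|_l^q/J$ by Lemma \ref{window}. To prove \eqref{stepf}, we work on $\mathcal S_i$, conditionally on $\mathcal G_i$.

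\textbf{(i) Cubes.} Take a grid of cubes $\square^j$ of side $R$ and centers $z_j$, with an independent uniform shift. Let $F_{ij}=F_i\1_{\square^j\times\square^j}$. In slice $i$, replace by its mean the contribution of the paths that leave their initial open cube. Such a path either starts within $Re^{-w/2}$ of a face or moves by $e^{w/2}\sqrt h$. By \eqref{sc} and \eqref{lip}, the change is negligible after averaging over the shift. The same holds if the change is made in each $\Delta_h(F_{ij})$ separately.

After the change the cubes are independent. Telescoping the difference of the two products replaces $\Delta_h(F_i)$ by $\sum_j\Pi_j\Delta_h(F_{ij})$, where $0\le\Pi_j\le1$ and
\begin{align}\label{Pi}
|\Pi_j-e^{-\langle F_i,P_h\rangle}|\le C\|F_i\|_n^q+\langle F_{ij},P_h\rangle .
\end{align}

\textbf{(ii) Regular cubes.} Call $\square^j$ regular if $|\bar F_i-\lambda_i(z_j)|\le e^{-w}\lambda_i(z_j)$ on $(2\square^j)^2$, where $2\square^j$ is the doubled cube. Since $R/\sqrt{h_+}\le e^{-cw^2}$, H\"older's inequality shows that the oscillation of $\bar F_i$ on this set is at most $e^{-cw^2}\inf F_i^*$. So $\bar F_i\le e^{-w}F_i^*$ on the other cubes, and they are negligible on both sides of \eqref{stepf}.

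\textbf{(iii) Fluctuations near the slice.} Let $\eta=F_i/\bar F_i$, which has conditional mean $1$. Each value of $\eta$ is a $\mathcal G_i$-measurable average of products of two independent normalized kernels. These are conditional expectations of the kernels in Lemma \ref{window}, with $k\asymp w^2$. Hence, with $q_1=p_c-w^{-2}$,
\begin{align}\label{eta}
\E(|\eta-1|^q\,|\,\mathcal G_i)\le n^{-1+o(1)},\qquad\E(|\eta-1|^{q_1}\,|\,\mathcal G_i)\le n^{-p_c+o(1)}.
\end{align}
For a regular cube let $\mathcal T_j=\{\eta\le e^{w^2}\text{ on }(\square^j)^2\}$. The function $F_i$ is smoothed by $P_{h_-}$ in each variable. So its supremum on $(\square^j)^2$ is at most $e^{Cw}$ times its average on $(2\square^j)^2$, and $\PP(\mathcal T_j^c|\mathcal G_i)=n^{-\infty}$. The terms $\1_{\mathcal T_j^c}\Pi_j\Delta_h(F_{ij})$ define $\mathfrak n$. The bound on $\mathfrak n$ follows from the first part of \eqref{eta}.

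On $\mathcal T_j$ we have $\|F_{ij}\|_n\le e^{w^2}\|\bar F_i\1_{(\square^j)^2}\|_n$. By \eqref{sc}, the conditional $L^q$-norm of $\langle F_i,P_h\rangle-\mathsf m_i$ is at most $e^{Cw^2}\|F_i^*\|_n\le e^{-w^3/2}$. Together with \eqref{Pi}, this lets us replace $\Pi_j$ by $e^{-\mathsf m_i}$ on $\mathcal T_j$.

\textbf{(iv) The main term.} Write $\langle F_{ij},\Z_h\rangle=\bar\eta\bar X$, where $\bar X=\langle\bar F_i\1_{(\square^j)^2},\Z_h\rangle$. Then $\bar X$ is $(1+n^{-\infty})\lambda X_n$ with $\lambda=\lambda_i(z_j)$. Given the slice, $\bar\eta$ is an average of values of $\eta$, so it has mean $1$ and satisfies \eqref{eta}. For $\bar\eta\le e^{w^2}$ and $z\ge0$,
\begin{align*}
|\Psi(\bar\eta z)-\Psi(z)-z\Psi'(z)(\bar\eta-1)|&\le C|\bar\eta-1|^{q_1}\min(1,z^{q_1},e^{w^2}z^2)\\
&\le C|\bar\eta-1|^{q_1}\sum_{0\le s\le Cw^2}e^{-q_1s}\Psi(e^sz).
\end{align*}
Take expectations on $\mathcal T_j$ with $z=\bar X$. The linear term is negligible, because $\E(\bar\eta-1;\mathcal T_j)=n^{-\infty}$ and $z\Psi'\le2\Psi$. By \eqref{eta} and \eqref{Gup},
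\[
\E\big[\Psi(\langle F_{ij},\Z_h\rangle);\mathcal T_j\,\big|\,\mathcal G_i\big]=hR^d\big(\psi_n(\lambda)+O(\varepsilon_n)e^{\sigma n}\lambda^q\big).
\]
The same holds for $\Z'$. Subtract, and average over the shift of the grid.
\end{proof}

Let $\mathcal N_l$ be the supremum of $e^{-\sigma x}|\delta G(n',x)|$ over $l\le n'\le2l$ and $x\ge w(n')^3/2$.

\begin{lemma}\label{slave}
\begin{enumerate}[(i)]
\item $|\Delta_H(F)|\le C(\mathcal N_l+\varepsilon_l)\|F\|_l^q$.
\item Suppose that $\sigma=O(1/l)$, and that $\delta G(n',x)\ge n'^{-3-1/d}$ for $l\le n'\le2l$ and $w(n')^3/2\le x\le2n'$. Then $\Delta_H(F)\ge-l^{-\infty}H\langle F^q+F,P_H\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $|\Delta_H|\le1$, we may assume $\|F\|_l\le e^w$. The last two terms of \eqref{stepf} then have total weight at most $n^{-c}\|F\|_l^q$. By \eqref{weights}, the best constant in (i) at scale $l$ is at most $C(\mathcal N_l+\varepsilon_l)$ plus $n^{-c}$ times the best constant at scale $n$. Iterate a bounded number of times with the same $\sigma$, and finish with \eqref{crude}.

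In (ii), the integrand in the first term of \eqref{stepf} is nonnegative where $\lambda_i\ge e^{-n}$. Elsewhere $\lambda_i^q\le e^{-n/d}\lambda_i$, and the second bound in \eqref{weights} applies. The same iteration, with arbitrarily many steps, gives any negative power of $l$.
\end{proof}

\subsection{Constant test functions}
Let $u=\int U_i(x_0,0)dx_0$ and $v=\int V_i(0,y_0)dy_0$, where now the intervals of length $h_+$ next to slice $i$ are also removed. For $F\equiv\lambda$, every value of $\bar F_i$ has the law of $\lambda uv$. Put
\[
\bar G(y)=\int_y^{y+k}(G+G')(n,x)\,dx .
\]

\begin{lemma}\label{law}
There is $c_d>0$, depending only on $d$, such that if $|\phi^{(j)}(z)|\le z^{q-j}$ for $j=0,1,2$, then
\[
\E\phi(uv)=\phi(1)+c_d\int_k^\infty\phi(e^y)e^{-p_cy}\,\bar G(y)\,dy+O(kn^{-1-c}).
\]
\end{lemma}
\begin{proof}
If $\phi$ is supported in $[0,e^{k+1}]$, then $|\phi(z)-\phi(1)-\phi'(1)(z-1)|\le C|z-1|^{p_c-1/k}$. The claim then follows from Lemma \ref{window} with $\sigma=1/k$, and from \eqref{Gup}. So we may assume that $\phi$ is supported in $[e^k,\infty)$.

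Expand $v-1$ in martingale increments over its slices. The increment at distance $s\geq h_+$ from slice $i$ has the form $\int f_s(M'_h-1)$, where $\E f_s=P_s$. By Lemma \ref{window}, $\E\|f_s-P_s\|_{L^q}^q\le kn^{-1+o(1)}\|P_s\|_{L^q}^q$. By Lemma \ref{upper} and \eqref{vbe}, replacing every $f_s$ by $P_s$ gives an error with $q$-th moment at most $n^{o(1)}(k/n)^2$. By \eqref{sc}, we may also freeze $P_s$ on cubes of side $R$ and keep only the paths that stay in one cube. Do the same for $u-1$. The product $(u-1)(v-1)$ has $q$-th moment at most $n^{o(1)}(k/n)^2$ as well.

Thus $uv-1$ is approximated by a sum of independent centered variables $Y_j$ with $\sum\E|Y_j|^q\le kn^{-1+o(1)}$. By \eqref{lip}, the error in $\E\phi(uv)$ is $O(kn^{-1-c})$. Since $\phi$ vanishes on $(-\infty,2]$,
\[
|\phi(1+s+y)-\phi(1+s)-y\phi'(1+s)-\phi(1+y)|\le C|y|^q(1\wedge|s|).
\]
Adding the $Y_j$ one at a time gives $\sum_j\E\phi(1+Y_j)$, with an error of the same order. Because of the support of $\phi$, bounded shifts of its argument cost $n^{-\infty}$. So the terms coming from $u$ sum to
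\[
\int_{h_+}^t\!ds\int dz\ \frac{\E\phi(P_s(z)X_n)}{hR^d}+n^{-\infty},\qquad He^{-w}\le t\le H .
\]
Let $\nu$ be the law of $n+\log X_n$, weighted by $X_n^{p_c}/(hR^d)$. Then $G(n,\cdot)$ is the convolution of $\nu$ with $e^{p_cx}\Psi(e^{-x})$, a kernel with exponential tails. Under $P_s(z)^{p_c}dzds$, the variable $\log s$ is uniform, and $\log P_s(z)+\frac d2\log s$ has a fixed law with exponential tails. Moreover, $n+\frac d2\log s$ covers $[0,k]$ up to $O(w^2)$. By \eqref{Gup}, the last display therefore equals
\[
c_d\int\phi(e^y)e^{-p_cy}\Big(\int_y^{y+k}G(n,x)dx+O(n^{-2+o(1)}e^{b(n)y})\Big)dy .
\]
The error is $n^{-1+o(1)}$. The terms coming from $v$ give the same formula with $G'$.
\end{proof}

\begin{proposition}\label{flat}
Let $\square$ be a cube of side between $e^{w/2}\sqrt H$ and $e^{2w}\sqrt H$. Let $F=\lambda\1_{\square\times\square}$ or $F=\lambda\1_{\square\times\R^d}$, where $x=l-\log\lambda\ge w^3/3$. Then
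\begin{align}\label{rec}
\frac{\Delta_H(F)}{H|\square|\lambda^{p_c}}={}&\delta G(n,x+k)+c_d\int_k^{x\vee k}\delta G(n,x+k-y)\,\bar G(y)\,dy\nonumber\\
&+O\big(kn^{-1-c}\mathcal N_n+\varepsilon_n\big)e^{\sigma x}.
\end{align}
For $F=\lambda\1_{\square_l\times\square_l}$ the left side is $\delta G(l,x)$.
\end{proposition}
\begin{proof}
Here $\|F\|_l^q\asymp H|\square|\lambda^{p_c}e^{\sigma x}$. By \eqref{mom}, points outside $\square$ or within $e^{w/4}\sqrt H$ of its boundary are negligible. At the other points, $\bar F_i$ is within $n^{-\infty}\lambda$ in $L^q$ of a copy of $\lambda uv$. Let $\lambda_*=e^{l-w^3/4}$. We distinguish three ranges of values of $F_i$, and of $\lambda_i$.

(a) \emph{Values above $e^{n+w}$.} These can be deleted from $F_i$ at negligible cost, because $|\Delta_h(F_1)-\Delta_h(F_2)|\le2\langle|F_1-F_2|,P_h\rangle$.

(b) \emph{Values in $[\lambda_*,e^{n+w}]$.} They confine $\log uv$ to an interval of length at most $2k$ that is far from $0$. By Lemma \ref{law}, \eqref{Gup} and \eqref{eta}, they contribute $O(kn^{-1-c})\|F\|_l^q$ to $\sum_i\E\|F_i\|_n^q$ and to \eqref{weights}.

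(c) \emph{Values below $2\lambda_*$.} The event $\mathcal S_i^c\cup\{\mathsf m_i>e^{-w}\}$ has probability at most $e^{Cw}\|F\|_l^q$, by Markov's inequality. On it, these values contribute at most $e^{Cw}(\lambda_*e^{-l})^q\|F\|_l^q$ in total, which is negligible.

By (a)--(c) and Lemma \ref{slave} (i) at scale $n$, the last two terms of \eqref{stepf} belong to the error in \eqref{rec}. Likewise, in the first term we may drop the factor $\1_{\mathcal S_i}e^{-\mathsf m_i}$ if we multiply $\delta\psi_n$ by a smooth cutoff $\chi$, with $\chi=1$ below $\lambda_*$ and $\chi=0$ above $2\lambda_*$. What remains is an average over $i$ of $\E\phi(uv)$, where $\phi(z)=\lambda^{-p_c}(\chi\,\delta\psi_n)(\lambda z)$.

The function $e^{-\sigma x}\delta G(n,x)$ is analytic in $|\mathrm{Im}\,x|<1$, and bounded there as in \eqref{crude}. By the two-constants theorem, it is $O(\mathcal N_n+n^{-10})$ within distance $1/\log n$ of $[k,\infty)$. By Cauchy's formula, its first two derivatives on $[k,\infty)$ are $O((\mathcal N_n+n^{-10})\log^2n)$. So Lemma \ref{law} applies to a multiple of $\phi$, and gives \eqref{rec}.
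\end{proof}

\section{Proof of Theorems \ref{main}--\ref{reg}}\label{s.9}

\begin{proposition}\label{dr}
For every limit point, $b(n)\sim2/n$ and $c_d\alpha(n)\sim2/n^2$. For each fixed $K$,
\begin{align}\label{shape}
G(n,x)=(1+o(1))\,\alpha(n)e^{b(n)x}\qquad\text{uniformly in }\ w^3/2\le x\le K/b(n).
\end{align}
\end{proposition}
\begin{proof}
Take $\Z'=\W$, so that $G'=n^{-\infty}$, and take $\sigma=2b(n-\sqrt n)\le Cb(n)$. Apply Proposition \ref{flat} to $\square_n$ and all $H\in[e^{-w/4}h_n,e^{w/4}h_n]$, with one common finer scale. It shows that the left side of \eqref{rec} equals $G(n,x)+O(n^{-2-c})e^{\sigma x}$ for all these $H$ and both choices of $F$. The other values of $\zeta_n$ are negligible, by \eqref{sc} and the bound $\bar m_q(t)\le C^{1+t/h_{n-\sqrt n}}$. Averaging over $H=\zeta_n$ and using \eqref{expo}, we get \eqref{shape}. The same argument gives $\alpha(n')\sim\alpha(n)$ for $|n'-n|\le w^2$.

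Let $L=\min(\alpha(n)^{-1/2},b(n)^{-1})=n^{1+o(1)}$. For $t\ge0$ put
\[
A(t)=\alpha(n+Lt)/\alpha(n),\qquad \mathsf b(t)=L\,b(n+Lt),\qquad g=c_dL^2\alpha(n).
\]
These are bounded, by \eqref{Gup}. Sum \eqref{rec} over consecutive steps, with $\sigma=2/L$, and insert \eqref{shape}. For fixed $0\le s<t$ and $y>0$ this gives
\[
A(s)e^{\mathsf b(s)y}=A(t)e^{\mathsf b(t)(y+t-s)}+g\int_s^tA(r)^2(y+r-s)e^{\mathsf b(r)(y+r-s)}dr+o(1).
\]
The error is locally uniform. Hence, along subsequences, $(A,\mathsf b)$ converges locally uniformly on $[0,\infty)$ to a solution of
\[
\dot A=-\mathsf bA,\qquad\dot{\mathsf b}=-gA,\qquad A(0)=1,\qquad\max(g/c_d,\mathsf b(0))=1 .
\]
The quantity $\mathsf b^2-2gA$ is conserved. It is nonnegative, since otherwise $\mathsf b$ would become negative. So $r(n)=2c_d\alpha(n)/b(n)^2$ satisfies $\limsup r\le1$.

In the limit system, $\dot r=-\mathsf br(1-r)$ and $\dot{\mathsf b}=-r\mathsf b^2/2$. Suppose that $r(n)\le1-\delta$ for some large $n$, and let $n'=n+1/b(n)$. Then $r(n')\le(1-\delta')r(n)$ and $b(n')\ge b(n)/2$, where $\delta'>0$ depends only on $\delta$. Iteration gives scales $n_i\le C2^i$ with $r(n_i)\le(1-\delta')^i$. This contradicts $r(n)=n^{o(1)}$. Hence $r\to1$. Then $1/b$ increases by $(\frac12+o(1))(n'-n)$ on each such step, and the proposition follows.
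\end{proof}

Write $\Z'\preceq\Z$ if $\Delta_t(F)\ge0$ for all $t>0$ and all bounded $F\ge0$ with compact support.

\begin{proposition}\label{order}
For two limit points, either $\Z'\preceq\Z$, or $\Z\preceq\Z'$, or
\begin{align}\label{close}
|\delta G(n,x)|\le n^{-3-\frac1{2d}}e^{5x/n}\qquad\text{for all large $n$ and all }x\ge w^3/2 .
\end{align}
\end{proposition}
\begin{proof}
\textbf{(i) Linearization.} With $\tau=\log n$, let $f_\tau(y)=n^2e^{-2y}\delta G(n,ny)$ if $ny\ge w^3/2$, and $f_\tau(y)=0$ otherwise. Put $\|f\|=\sup_{y\ge0}e^{-3y}|f(y)|$ and $\mathsf F(\tau)=\sup_{\tau'\ge\tau}\|f_{\tau'}\|$. This is finite by \eqref{Gup} and Proposition \ref{dr}. The same two results give
\[
c_d\bar G(y)=kn^{-2}\big(4e^{2y/n}+o(1)e^{3y/n}\big).
\]
So \eqref{rec}, with $\sigma=5/n$, is one step of an Euler scheme along characteristics for
\[
(\partial_n+\partial_x)\delta G(n,x)=-\frac4{n^2}\int_0^xe^{2y/n}\,\delta G(n,x-y)\,dy .
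\]
In terms of $f$, this equation is $-\partial_\tau f=\mathcal Lf$, where
\[
\mathcal Lf(y)=(1-y)f'(y)-2yf(y)+4\int_0^yf .
\]
Let $T_s$ be the semigroup of its mild solutions. The integral term of such a solution is Lipschitz along characteristics, with a constant controlled by $\|f\|$. Hence the scheme is consistent for bounded measurable data. By Gr\"onwall's lemma, for bounded $s\geq1$,
\begin{align}\label{lin}
\|f_{\tau-s}-T_sf_\tau\|\le o(1)\,\mathsf F(\tau)+n^{-1-\frac1d+o(1)}.
\end{align}
The last term is the sum of $O(n/k)$ errors of size $n^2\varepsilon_n$.

\textbf{(ii) The unstable mode.} We have $\mathcal L1=2y$ and $\mathcal Ly=1-y$. So $\mathcal L$ acts on affine functions with eigenvalues $1$ and $-2$, and $\mathcal L(1+y)=1+y$. Moreover $(\mathcal Lf)''=(1-y)f'''-2(1+y)f''$. Solving this transport equation, we find in the sense of distributions
\[
(T_sf)''=e^{-2s}E\,\phi'',\qquad\phi(y)=f\big(1+(y-1)e^{-s}\big),\quad E(y)=e^{-2(y-1)(1-e^{-s})}.
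\]
Since $E\phi''=(E\phi)''-2(E'\phi)'+E''\phi$, the function $T_sf$ is within $Ce^{-2s}\|f\|$ of an affine function. Therefore
\begin{align}\label{gap}
\inf_{D\in\R}\|T_sf-D(1+y)\|\le Ce^{-s}\|f\| .
\end{align}

\textbf{(iii) The sign of $\delta G$.} Suppose that \eqref{close} fails. Then there are arbitrarily large $\tau$ with $2\|f_\tau\|\ge\max(\mathsf F(\tau),e^{-(1+\frac1{2d})\tau})$. Fix $S$ large, and apply \eqref{lin} and \eqref{gap} from $\tau+S$. For some $D$ and all $s\in[0,1]$,
\[
\|f_{\tau-s}-De^s(1+y)\|\le\big(Ce^{-S}+o(1)\big)\mathsf F(\tau).
\]
Taking $s=0$ shows that $|D|\ge\mathsf F(\tau)/4$. After passing to a subsequence and possibly exchanging the flows, we have $D>0$. Then $f_{\tau-s}\ge\mathsf F(\tau)/8$ on $[0,2]$. So the hypothesis of Lemma \ref{slave} (ii) holds for $l\in[N,N+d]$, where $N=e^{\tau-1}\to\infty$.

\textbf{(iv) Return to scale one.} Let $q_l=p_c-5/l$. Let $\mathcal D(l)\geq0$ be the least constant such that
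\[
\Delta_t(F)\ge-\mathcal D(l)\,t\,\langle F^{q_l}+F,P_t\rangle\qquad\text{for all }F\ge0,\ t\in[h_{l+d},h_l].
\]
By (iii), $\mathcal D(N)=N^{-\infty}$. Suppose that $\mathcal D(l)\le\mathcal D\le1$ with $\mathcal D>0$. Delete the values of $F$ above $\Lambda=(\mathcal Dt)^{-d}$. This costs at most $2\mathcal Dt\langle F^{q_{l/2}},P_t\rangle$. Below $\Lambda$ we have $F^{q_l}\le C\mathcal D^{-5d/l}F^{q_{l/2}}$. Now cut an interval of scale $l/2$ into equal intervals of scale $l$, and telescope as in \eqref{tele}, without strips. By \eqref{mom},
\[
\mathcal D(l/2)\le C\,\mathcal D^{\,1-5d/l}.
\]
Iterate from $N$ down to some $l\in[l_0,2l_0]$, where $l_0$ is large and fixed. This gives $\mathcal D(l)\le N^C\mathcal D(N)^{1/2}\to0$. For a given $t$, choose $l_0$ with $h_{l_0}\le t$. One more telescoping sum, with constants depending only on $t$, $l_0$ and $F$, gives $\Delta_t(F)\ge0$.
\end{proof}

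\begin{proof}[Proof of Theorem \ref{main}]
Let $\Z$ and $\Z'$ be limit points with the same $\vartheta$, possibly for different mollifiers. Let $\Z^{(\varrho)}$ be $\Z$ rescaled as in Theorem \ref{props} (iii). It is a limit point with parameter $\varrho\vartheta$. Its function $G$ is $G(n-\frac d2\log\varrho,x)$, except for $n$ within a bounded distance of a power of $2$, where $w$ jumps.

Suppose that \eqref{close} held for the pair $(\Z^{(\varrho)},\Z')$ at two values of $\varrho$. Then $G(n+s,x)-G(n,x)=O(n^{-3-1/(2d)})$ for some $s>0$, for $x\asymp n$ and $n$ as above. Summing over $n$ between $2^j$ and $2^{j+1}$, with $x=2^j$, contradicts Proposition \ref{dr}. So $\Z^{(\varrho)}$ and $\Z'$ are ordered for all $\varrho$ but at most one.

Since $z^{\bar p}=c\int_0^\infty\Psi(\lambda z)\lambda^{-1-\bar p}d\lambda$, the relation $\preceq$ implies the same order for $m_{\bar p}$, and hence for $\Gamma_{\bar p}$. Therefore
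\[
\Z^{(\varrho)}\preceq\Z'\preceq\Z^{(\varrho')}\qquad\text{for }\varrho<1<\varrho',
\]
with at most one exceptional value. Let $\varrho,\varrho'\to1$ and use the continuity in time. Then $\Z_t$ and $\Z_t'$ have the same Laplace functional for every $t$. By \textbf{[P1]}--\textbf{[P3]}, their kernels have the same finite-dimensional distributions. With Lemma \ref{limit}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorems \ref{props} and \ref{reg}]
Theorem \ref{props} follows from Lemma \ref{limit} and uniqueness. By time reversal, $u_t$ has the law of $M_t$. Its $p$-th moment is finite for $p<p_c$ and grows at rate $\Gamma_p$. Since $\Gamma_{p_n}=e^{2n/d}$ and $b(n)\sim2/n$, we get the limit in Theorem \ref{reg} (i). In particular $\Gamma_p\to\infty$ as $p\uparrow p_c$, and $m_p(t)\ge e^{\Gamma_pt}$ gives $m_{p_c}(t)=\infty$. Part (ii) is \eqref{mom} with $\sigma=1/d$.

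Suppose that the bound in (iii) held for $M_t$. By conditioning, it would hold for $M_h$ with $h\le t$. Then $\|M_h-P_{\sqrt h}M_h\|_{\bar p}\le Ch^{\delta/4}$, while \eqref{sa} gives $\|P_{\sqrt h}M_h-1\|_{\bar p}\le Ch^c$. This contradicts (ii).
\end{proof}

\appendix
\section{The critical point exceeds the $L^2$ threshold}
On the lattice this is due to Birkner and Sun \cite{BS} and Berger and Toninelli \cite{BT}. We adapt their fractional moment method, which comes from the study of pinning models \cite{GLT}.

\begin{proposition}
There is $\beta>\beta_2$ such that, in the model of Section \ref{s.2}, $\sup_tm_{7/4}(t)<\infty$. Hence $\beta_c>\beta_2$.
\end{proposition}
\begin{proof}
\textbf{(i) Reduction.} Let $D$ have generator $\Delta$, and put $\ell_t=\int_0^t\kappa(D_s)ds$ and $c_0=\beta\kappa(0)^{-1/2}$. Size-bias the noise along one path $B$. Then apply Jensen's inequality conditionally on the Brownian motion $\omega_t=\kappa(0)^{-1/2}\int_0^t\!\int\varphi(y-B_s)\xi(ds,dy)$. This gives $m_{7/4}(t)\le\E Y_t^{3/4}$, where
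\[
Y_t=\mathbf E^D\exp\Big(\beta^2\ell_t+c_0\int_0^t\dot\ell\,d\omega-\frac{c_0^2}2\int_0^t\dot\ell^2ds\Big).
\]
Cut time into intervals of length $T$. Write $Y=\sum_IY_I$, according to the set $I$ of intervals in which $D$ visits the closed unit ball. Let $\mathcal A$ be an event for $\omega$ on $[0,T]$ with $\PP(\mathcal A)\le\eta^3$. Let $f=\eta$ on $\mathcal A$ and $f=1$ elsewhere, and let $f_i$ be its copy on interval $i$. By H\"older's inequality, $\E Y_I^{3/4}\le2^{|I|}(\E Y_I\prod_{i\in I}f_i)^{3/4}$. By Girsanov's theorem, the last expectation is at most $KP_{2j_1T}K\cdots P_{2j_mT}K1(0)$. Here the $j_i\geq0$ are the gaps of $I$, and
\[
K\phi(x)=\mathbf E_x\big[e^{\beta^2\ell_T}\,\E f(\omega+c_0\ell)\,\phi(D_T);\text{visit}\big].
\]
At $\beta_2$ there is a positive, radially decreasing solution of $\Delta g+\beta_2^2\kappa g=0$, equal to $|x|^{2-d}$ for $|x|\ge1$. Put $g_0=g+T^{1-d/2}$ and $g_1=ge^{-|x|/\sqrt T}$. Then $P_{2jT}g_1\le C(1+j)^{-d/2}g_0$. Since $\frac34\cdot\frac d2>1$, it suffices to arrange $Kg_0\le\delta g_1$ for a small constant $\delta$. For fixed $T$ and $\eta$, the kernel $K$ at most doubles when $\beta$ is increased slightly. So we may take $\beta=\beta_2$.

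Let $\widehat{\mathbf P}_x$ be the $g$-transform, under which $D$ has the inward drift $2\nabla\log g$. Outside the unit ball, $|D|$ is then a Bessel process of dimension $4-d$, run at speed $2$. A visit has probability at most $Ce^{-2|x|/\sqrt T}$. Given a visit, $|D_T|/\sqrt T$ has bounded moments. By the Cauchy--Schwarz inequality,
\[
Kg_0\le Cg_1\Big(\eta+\sup_x\widehat{\mathbf P}_x\otimes\PP\big(\text{visit},\ \omega+c_0\ell\notin\mathcal A\big)\Big)^{1/2}.
\]
It remains to make the supremum small.

\textbf{(ii) Choice of $\mathcal A$.} Rescale diffusively to $[0,1]$ and let $T\to\infty$, along sequences for which $|x|/\sqrt T$ converges. The limit law of the time of the first visit has no atom at $1$. After this visit, the cycles between the spheres of radii $1$ and $2$ have independent, identically distributed durations and contributions to $\ell$.

For $d\ge4$ the durations have a finite moment of order $\frac34$. So $\ell_T/\sqrt T\to\infty$ in probability on the event of a visit, and we take $\mathcal A=\{\omega_1\ge C(\eta)\}$.

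For $d=3$, the rescaled $|D|$ converges to a reflecting Brownian motion. By the law of large numbers for the cycles, $c_0\ell$ converges to a positive multiple $\Lambda$ of its local time, and a visit corresponds to $\Lambda_1>0$. Let
\[
\mathcal Q(\omega)=\sum_{i=1}^j2^{i/2}\sum_{|I|=2^{-i}}\omega(I)^2,\qquad\mathcal A=\{\mathcal Q-\E\mathcal Q\ge j^{3/4}\},
\]
where $I$ runs over dyadic intervals. As a quadratic form in $\dot\omega$, $\mathcal Q$ has norm at most $3$ and squared Hilbert--Schmidt norm at most $Cj$. Thus $\PP(\mathcal A)\le Cj^{-1/2}$. Given $\Lambda$, the variable $\mathcal Q(\omega+\Lambda)-\mathcal Q(\omega)$ is Gaussian with mean $\mathcal Q(\Lambda)$ and variance at most $12\mathcal Q(\Lambda)$.

The number $N_i$ of intervals of length $2^{-i}$ charged by $\Lambda$ has mean at most $C2^{i/2}$. By the Cauchy--Schwarz inequality, used twice, $\mathcal Q(\Lambda)\ge\Lambda_1^2j^2/\sum_i2^{-i/2}N_i$. Also $\PP(0<\Lambda_1\le a)\le Ca$. These bounds are uniform in the starting point. Hence $\PP(\Lambda_1>0,\ \omega+\Lambda\notin\mathcal A)\to0$ uniformly as $j\to\infty$. We choose $\eta$, then $j$, and then $T$.
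\end{proof}

\end{document}
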